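# The image of the Magnus representation of the Torelli group

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Magnus representation maps the Torelli group of a genus $g$ surface with one boundary component into a unitary group $\Gamma$ over a Laurent polynomial ring. We show that for $g\ge 11$ the image has infinite index in $\Gamma$, and even in its own closure for the augmentation topology. The obstructions are higher signatures. On the other hand, for $g\ge 6$ that closure has finite index in $\Gamma$, and it contains the image of the Johnson kernel as a normal subgroup with solvable quotient.

## 1. Introduction

Let $\Sigma$ be a compact oriented surface of genus $g$ with one boundary component. An automorphism of $H=H_1(\Sigma;\mathbb Z)$ comes from a homeomorphism fixing the boundary exactly when it preserves the intersection form. The mapping classes acting trivially on $H$ form the Torelli group $\mathcal I$. It contains the Johnson kernel $\mathcal K$, which is generated by twists about separating curves.

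The same realization problem arises on the universal abelian cover $\widetilde\Sigma$. Let $R=\mathbb Z[H]$, with augmentation ideal $I$. Let $M\cong R^{2g}$ be the first homology of $\widetilde\Sigma$ relative to the fiber over a basepoint in $\partial\Sigma$. The *Magnus representation* $r$ is the action of $\mathcal I$ on $M$. It preserves the boundary map $\partial:M\to R$ and, by a theorem of Morita [Mor93], an $R$-valued intersection form. Its image therefore lies in
$$\Gamma=\{A\in \mathrm{GL}(M):\ \partial A=\partial,\ \langle Ax,Ay\rangle=\langle x,y\rangle\}.$$
The congruence subgroups $\Gamma(I^k)$ define the *$I$-adic topology* on $\Gamma$.

**Question 1.1.** Is $r(\mathcal I)$ equal to $\Gamma$, at least up to finite index?

**Question 1.2.** How much of $\Gamma$ can be approximated by $r(\mathcal I)$, and how much is realized exactly?

These are concrete forms of Morita's problem of determining the images of the Magnus and related representations [Mor99, §6.8, Problem 6.24]. The corresponding problem for the Burau representation is due to Birman [Bir74]. There, Salter [Sal21a] proved density in the unitary group for five or more strands and conjectured equality. Lee [Lee24] showed that equality fails for three strands. For automorphisms of free groups of rank at least four, where no form is present, Bachmuth–Mochizuki [BM85] proved that the condition $\partial A=\partial$ characterizes the image.

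For the Torelli group, most work has concerned the kernel of $r$ [Suz02, CF10, CP11]. There are arithmeticity theorems for various finite covers [Loo97, GLLM15], but they do not describe the image over $R$. Our first result answers Question 1.1 negatively in every large genus.

**Theorem A (Infinite index).** *Let $g\ge 11$ and set*
$$\rho=\sum_{\substack{11\le d\le g\\ d\equiv 3\ (4)}}\left[\binom{2g}{d}-\binom{2g}{d-2}\right].$$
*There is a homomorphism $\Gamma\to\mathbb Z^\rho$ that kills $r(\mathcal I)$ and maps every $\Gamma(I^k)$ onto a subgroup of finite index. In particular, $r(\mathcal I)$ has infinite index in $\Gamma$.*

Our second result addresses Question 1.2.

**Theorem B (Structure of the image).** *Let $g\ge6$, and let $\Gamma_0$ be the $I$-adic closure of $r(\mathcal I)$ in $\Gamma$.*

1. *$r(\mathcal K)$ contains a term of the derived series of $\Gamma$.*
2. *$\Gamma_0=r(\mathcal I)\,\Gamma(I^N)$ for some $N$.*
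3. *$r(\mathcal K)$ is normal in $\Gamma_0$.*
4. *$\Gamma_0$ has finite index in $\Gamma$.*

Thus, for $g\ge 11$, the group $\Gamma_0/r(\mathcal K)$ is solvable and contains $r(\mathcal I)/r(\mathcal K)\cong\Lambda^3H$ with infinite index. Some matrices in $\Gamma$ are realized by mapping classes modulo every power of $I$, although no nonzero power of them is realized exactly.

**Remark 1.3 (What is not determined).** We do not compute the index of $\Gamma_0$, and we do not claim that signatures detect all of $\Gamma_0/r(\mathcal K)$. The genus bounds have not been optimized.

**The argument: overview.** Inverting one element of $R$ per handle makes most of $M$ hyperbolic. Lifted Dehn twists then produce all elementary unitary matrices of sufficiently deep level. These localizations cover every character of $H$ except the trivial ones, and Theorem B comes from patching them together. For Theorem A we build an isometry of a hyperbolic module with a nonzero higher signature, and insert it into one such localization.

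**Relationship with surgery theory.** Our invariant is Lusztig's signature for families of flat line bundles [Lus72]. Shaneson's splitting [Sha69] explains why isometries with nonzero invariant should exist in large rank. The difficulty is to reduce the rank. A class of degree $d$ requires a ring of Krull dimension $d+1$, while the corresponding localization of $M$ supplies only $d-1$ hyperbolic planes. This is below the usual stable range, so we prove the destabilization result that we need.

**Relationship with Hermitian $K$-theory.** The group $\Gamma$ is not one of the usual hyperbolic unitary groups, because all absolute cycles in $M$ vanish at the trivial character. We use theorems of Bak, Hazrat, Vavilov and Zhang only after localizing. The patching follows the pattern of Bak's localization–completion method [Bak91].

**Organization.** Section 2 sets up the form and its hyperbolic charts. Section 3 realizes elementary matrices, Section 4 collects the $K$-theory, and Section 5 proves Theorem B. Sections 6 and 7 treat signatures and destabilization, and Section 8 proves Theorem A.

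## 2. The intersection form and its hyperbolic charts

### 2.1. Basic algebraic properties

**Standing notation.** We write $H$ multiplicatively, and $\bar q$ for the involution of $R$ induced by inversion. An element is *symmetric* if $\bar q=q$, and $R^+$ is the ring of symmetric elements. Set
$$Z=\ker\partial=H_1(\widetilde\Sigma),\qquad L=r(\mathcal K).$$
Let $B$ be a commutative $R$-algebra with a compatible involution. Then $\Gamma(B)$ is the group of automorphisms of $M\otimes B$ preserving $\partial$ and the form, and $\Gamma(B,\mathfrak a)$ is its congruence subgroup of level $\mathfrak a$. We omit $B$ when $B=R$. Commutators are $[x,y]=xyx^{-1}y^{-1}$.

We use the form $\langle\ ,\ \rangle_+$ of Church–Pixton [CP11, §3]. It is linear in the first variable and conjugate-linear in the second. It is unimodular by Poincaré–Lefschetz duality. If $c\in Z$ is the based lift of $\partial\Sigma$, then
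$$\langle x,y\rangle+\overline{\langle y,x\rangle}=\partial x\,\overline{\partial y},\qquad \langle x,c\rangle=\partial x. \tag{1}$$
Hence $\Gamma(B)$ fixes $c$. Since $\partial$ identifies $M/IM$ with $I/I^2$, we have $\Gamma=\Gamma(I)$. Since $R^\times=\pm H$, the elements of $\Gamma(I^2)$ have determinant $1$.

Reduction of $r$ modulo $I^2$ is the Johnson homomorphism. Johnson's theorems [Joh80, Joh85] therefore give
$$r(\mathcal I)\cap\Gamma(I^2)=L,\qquad r(\mathcal I)/L\cong\Lambda^3H. \tag{2}$$
The full mapping class group acts semilinearly on $M$, normalizing $\Gamma$ and $L$.

**Eichler transformations.** Let $u,v\in Z$ and $p\in R$ satisfy $\langle u,u\rangle=\langle u,v\rangle=0$ and $p-\bar p=\langle v,v\rangle$. Then
$$E(u,v,p)\,x=x+\langle x,v\rangle u+\langle x,u\rangle v+p\langle x,u\rangle u$$
defines an element of $\Gamma$. The same definition applies over other rings. Put $T(u,p)=E(u,0,p)$, and put $E(u,v)=E(u,v,0)$ when $v$ is isotropic. Direct substitution gives
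$$\begin{aligned}
E(u,v,p)E(u,v',p')&=E(u,v+v',p+p'+\langle v',v\rangle),\\
AE(u,v,p)A^{-1}&=E(Au,Av,p),\\
E(qu,v,p)&=E(u,\bar qv,q\bar qp),\\
E(u,v+qu,p)&=E(u,v,p+q+\bar q).
\end{aligned}\tag{3}$$
On a totally isotropic submodule, $E(u,v)$ is symmetric and biadditive.

Suppose that $e,e'\in Z$ are isotropic with $\langle e,e'\rangle=1$. Let $u,w\in Z$ be isotropic, and orthogonal to each other and to $e,e'$. We allow $u=w$. Then $E(e',q'w)$ fixes $u$ and sends $qe$ to $qe+qq'w$, so
$$E(u,qq'w)=[E(e',q'w),E(u,qe)]. \tag{4}$$

### 2.2. Handles

The twist about a separating curve with lift $v$ acts as $T(v,1)$ [CP11, §4]. A *handle* is a one-holed torus $S$ in the interior of $\Sigma$. Write $c_S$ for a lift of $\partial S$, and $H_S^\perp\le H$ for the orthogonal complement of $H_1(S)$. Let $W_S\le Z$ be the submodule of classes supported above $\Sigma\setminus\operatorname{int}S$.

**Lemma 2.1.** *Let $S$ be a handle.*

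1. *If $S'$ is a handle disjoint from $S$, then $E(c_S,c_{S'})\in L$ for a suitable lift $c_{S'}$.*
2. *For $h\in H_S^\perp$ there is $P_h\in r(\mathcal I)$ with $P_hc_S=hc_S$ that acts trivially on $W_S/Rc_S$.*

*Proof.* (1) Form the connected sum of $\partial S$ and $\partial S'$ along an arc. The resulting pair of pants lifts to $\widetilde\Sigma$, so the new separating curve has a lift $c_S+c_{S'}$. Comparing its twist with those of the summands, as in [Sal21b, §8], gives
$$T(c_S+c_{S'},1)=T(c_S,1)\,T(c_{S'},1)\,E(c_S,c_{S'}).$$

(2) Push $S$ around a loop in its complement representing $h$. This mapping class lies in $\mathcal I$, and it becomes isotopic to the identity when $S$ is replaced by a disk. The lifted isotopy translates each lift of the disk by $h$. Capping off changes the first homology of the cover of $\Sigma\setminus\operatorname{int}S$ only by killing $Rc_S$. ∎

### 2.3. Charts

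Take disjoint handles $S_1,\dots,S_k$. In $S_i$ choose curves $\alpha_i,\beta_i$ meeting once, and let $a_i=[\alpha_i]\in H$ and $c_i=c_{S_i}$. Put
$$s=\prod_{i=1}^k(1-a_i)(1-a_i^{-1}).$$
Note that
$$s=q_0+\bar q_0,\qquad\text{where } q_0=s/(1-a_1)\in R. \tag{5}$$

For $i\ne j$, let $\beta$ be a band sum of $\beta_j$ and $\alpha_i$. Take the band to miss $\alpha_j$ and the other handles, and to cross $\partial S_i$ once. A neighborhood of $\alpha_j\cup\beta$ is a handle $S_{ij}$. Its boundary has a lift
$$c_{ij}=\pm\big((1-[\beta])\tilde\alpha_j-(1-a_j)\tilde\beta\big).$$
The curve $\beta$ crosses $\partial S_i$ twice, with opposite signs, in sheets differing by $a_i$. The local formula for the pairing [Sal21b, §3.2] gives
$$\langle c_{ij},c_i\rangle\in \pm H\,(1-a_i)(1-a_j),\qquad \langle c_{ij},c_l\rangle=0\quad(l\ne i,j). \tag{6}$$

A *hyperbolic family* consists of vectors $e_{\pm1},\dots,e_{\pm n}$ with $\langle e_i,e_{-i}\rangle=1$ for $i>0$ and $\langle e_i,e_j\rangle=0$ for $j\neq -i$. A subscript $s$ denotes localization at the powers of $s$.

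**Lemma 2.2.** *The $R_s$-span $P$ of the vectors $c_i,c_{ik}$ with $i<k$ has a hyperbolic basis $e_{\pm1},\dots,e_{\pm(k-1)}$. One can take $e_1=c_1$ and $e_{-1}\in R_s^\times c_{1k}$. If $k=g$, there is $o\in P^\perp$ with $\partial o=1$, and $\{e_{\pm i},c,o\}$ is a basis of $M_s$.*

*Proof.* By (6), $P$ is unimodular and the $c_i$ span a Lagrangian summand. Split off the plane spanned by $c_1$ and $c_{1k}$, and choose vectors dual to the remaining $c_i$. By (5), their skew-Hermitian Gram matrix has the form $\Theta-\Theta^*$. Adding combinations of the $c_i$ therefore makes them totally isotropic.

We have $M_s=P\oplus P^\perp$, and $\partial$ is surjective over $R_s$, so $o$ exists. The Gram determinant of the listed $2g$ vectors is a unit, so they form a basis. ∎

For $k=g$ we call this basis, together with $s$, a *chart*.

**Lemma 2.3.** *For each maximal ideal $\mathfrak m\not\supset I$ there is a chart with $s\notin\mathfrak m$. Consequently there are finitely many charts whose elements $s_1,\dots,s_\nu$ generate an ideal containing a power of $I$.*

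*Proof.* The character $\chi:H\to(R/\mathfrak m)^\times$ is nontrivial. Choose a basis $a_1,\dots,a_g$ of a Lagrangian summand with $\chi(a_1)\ne1$. Replace $a_i$ by $a_ia_1$ whenever $\chi(a_i)=1$. The resulting basis, like any basis of a Lagrangian summand, is realized by curves in disjoint handles. The last assertion follows because $R$ is Noetherian and Jacobson. ∎

## 3. Elementary matrices in the image

In Sections 3–5 we assume $g\ge6$ and put $n=g-1$. Fix a chart. Let $B$ be an $R$-algebra with involution in which $s$ is not a zero divisor. For symmetric $f\in B$, define
$$\mathcal E_B(f)=\big\langle E(u,qw):\ u,w\in\{e_{\pm1},\dots,e_{\pm n},c\},\ \langle u,w\rangle=0,\ q\in fB\big\rangle\le\Gamma(B_s).$$

**Proposition 3.1.** *For all large $m$, we have $\mathcal E_R(s^m)\le L$.*

*Proof.* Let $V_i$ be the set of $v\in W_{S_i}$ such that $E(c_i,v,p)\in L$ for some $p$. By (3), it is an additive group containing $Rc_i$. By Lemma 2.1, it is invariant under $H_{S_i}^\perp$, and it contains a boundary lift of every handle disjoint from $S_i$.

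*Step 1: obtaining all coefficients.* Let $1,j,k,l$ be distinct. Choose lifts with $c_k\in V_j$ and $c_{kl}\in V_1$. For each $h\in H_{S_j}^\perp$, some $E(c_j,hc_k,p)$ lies in $L$. It fixes $c_1$ and sends $c_{kl}$ to
$$c_{kl}+h^{-1}\langle c_{kl},c_k\rangle c_j.$$
Conjugating by it shows that the second summand lies in $V_1$. Since $H_{S_1}^\perp H_{S_j}^\perp=H$, equation (6) gives $sRc_j\subset V_1$.

For $1<i<g$, conjugating by $T(c_{ig},1)$ then gives $s^2Rc_{ig}\subset V_1$. These $c_{ig}$, together with $c_1,\dots,c_g$, span $Z_s\cap c_1^\perp$. Thus each $w\in Z_s\cap c_1^\perp$ satisfies $s^mRw\subset V_1$ for large $m$.

*Step 2: removing the unknown parameter.* Let such a $w$ be isotropic. For $q$ divisible by a large power of $s$, we know that $E(c_1,qw)T(c_1,p)\in L$ for some symmetric $p$.

The factor $T(c_1,p)$ commutes with every $E(c_1,\cdot,\cdot)$. Taking commutators for $w=e_2$ and $w=e_{-2}$, and using (4), gives $E(c_1,qc_1)\in L$ for all sufficiently divisible $q$.

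The factor $T(c_1,p)$ also commutes with the push $P_h$ of $S_1$ along $h=a_2$. Write $P_hw=w+q_wc_1$. Then $L$ contains
$$[P_h,E(c_1,qw)]=E\big(c_1,(h^{-1}-1)qw\big)\,E(c_1,h^{-1}qq_wc_1).$$
As $h^{-1}-1$ divides $s$, we get $E(c_1,qw)\in L$ for all sufficiently divisible $q$.

*Step 3: the other generators.* The classes $a_1,\dots,a_{g-1}$ form a Lagrangian basis of $H_{S_{1g}}^\perp$. Hence $S_{1g}$ belongs to a system of $g$ disjoint handles with the same $s$, and Steps 1 and 2 apply to $c_{1g}$. We now have all sufficiently deep generators involving $e_1$ or $e_{-1}$. Equation (4) with $(e,e')=(e_1,e_{-1})$ supplies the rest. ∎

## 4. Unitary $K_1$ in a chart

### 4.1. Hyperbolic unitary groups

For a commutative ring $B$ with involution, let $U_{2n}(B)$ be the isometry group of the skew-Hermitian module with hyperbolic basis $e_{\pm1},\dots,e_{\pm n}$. This is Bak's group with symmetry $-1$ and maximal form parameter.

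For an invariant ideal $\mathfrak a$, let $U(\mathfrak a)$ be the congruence subgroup. Let $FU(\mathfrak a)$ be generated by the $E(e_i,qe_j)$ and $T(e_i,p)$, where $j\ne\pm i$, $q\in\mathfrak a$ and $p=\bar p\in\mathfrak a$. Let $EU(\mathfrak a)$ be its normal closure in $FU(B)$.

We use the following results, valid for $n\ge3$.

* **(K1)** $[FU(B),U(\mathfrak a)]\le EU(\mathfrak a)$ (Bak–Vavilov [BV00]).
* **(K2)** If $B$ is a finitely generated ring, then $U(\mathfrak a)/EU(\mathfrak a)$ is a solvable group (Bak–Hazrat–Vavilov [BHV09]).
* **(K3)** If $\mathfrak b\subset\mathfrak a^2$ and every symmetric element of $\mathfrak b$ is $q+\bar q$ for some $q\in\mathfrak a^2$, then $EU(\mathfrak b)\le FU(\mathfrak a)$. This is a case of the inclusion for products of form ideals in [HVZ17, Lemma 1B]; see also [VZ20, Theorem 2].

**Lemma 4.1.** *If $\mathfrak a$ lies in the Jacobson radical, then every element of $U(\mathfrak a)$ of determinant $1$ lies in $EU(\mathfrak a)$.*

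*Proof.* The upper left block $\alpha$ is invertible. Block elimination by elements of $FU(\mathfrak a)$ reduces the matrix to $\operatorname{diag}(\alpha,\alpha^{*-1})$. Row reduction and Whitehead's identity reduce $\alpha$ to $\operatorname{diag}(\epsilon,1,\dots,1)$, with $\epsilon\in1+\mathfrak a$. The determinant condition says that $\epsilon=\bar\epsilon$. Now apply Whitehead's identity in the plane of $e_{\pm1}$, over the subring of symmetric elements. ∎

### 4.2. Comparison with $\Gamma$

Return to the setting of Section 3. Let $G_B(f)$ consist of those $A\in\Gamma(B_s)$ for which $A-1$ has entries in $fB$ in the chart basis. Such an $A$ induces an element $A'\in U(fB)$ on $\ker\partial$ modulo $c$, its *Levi part*. Extend $A'$ by the identity on $c$ and $o$. Writing $Ao=o+v+pc$ and using invariance of the form, we find
$$A=E(c,v,p)A',$$
with $p$ and the coordinates of $v$ in $fB$. In particular $G_B(f)$ is a group.

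Clearing denominators in the change of basis gives $m_0\ge1$, depending only on the chart, such that
$$\Gamma(B,s^{m_0}f)\le G_B(f),\qquad G_B(s^{m_0}f)\le\Gamma(B,f). \tag{7}$$
Since $n\ge3$, equation (4) gives
$$\mathcal E_B(f^2)\le[\mathcal E_B(f),\mathcal E_B(f)]. \tag{8}$$

**Lemma 4.2.** *Let $f$ be a symmetric multiple of $s$. If $A\in G_B(f^5)$ has Levi part in $EU(f^5B)$, then $A\in\mathcal E_B(f)$.*

*Proof.* By (5), every symmetric element of $sfB$ is $q+\bar q$ for some $q\in fB$. Hence $\mathcal E_B(f)$ contains $FU(sfB)$ and every $E(c,v,p)\in G_B(sf)$. The same observation shows that (K3) applies with $\mathfrak a=sfB$ and $\mathfrak b=f^5B$. ∎

The next lemma is the inductive step for patching charts. Write $R_{\rm loc}=(1+I)^{-1}R$.

**Lemma 4.3.** *Let $B$ be $R$ or $R_{\rm loc}$, let $J\subset B$ be an invariant ideal, and let $m\ge m_0$. There is $m'$ with the following properties.*

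1. *If $B=R$, some term of the derived series of $\Gamma(J+s^{m'}R)$ lies in $\mathcal E_R(s^m)\,\Gamma(J)$.*
2. *If $B=R_{\rm loc}$, every element of $\Gamma(B,J+s^{m'}B)$ of determinant $1$ lies in $\mathcal E_B(s^m)\,\Gamma(B,J)$.*

*Proof.* Let $B'$ be $B/J$ modulo its $s$-power torsion. As $B$ is Noetherian, $s^k(B/J)$ injects into $B'$ for some $k$. We may increase $m$ so that $m\ge k+m_0$. Put $m'=5m+m_0$.

By (7), the group $\Gamma(B,J+s^{m'}B)$ maps into $G_{B'}(s^{5m})$. An element $A$ of the kind in the statement has Levi part in $EU(s^{5m}B')$. In case (1) this is (K2), and in case (2) it is Lemma 4.1. By Lemma 4.2, the image of $A$ lies in $\mathcal E_{B'}(s^m)$.

Lift this image, one generator at a time, to $A_1\in\mathcal E_B(s^m)$. Both $A$ and $A_1$ are trivial modulo $J+s^kB$, and they agree over $B'$. Hence they agree modulo $J$. ∎

## 5. Structure of the image: proof of Theorem B

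Fix charts $s_1,\dots,s_\nu$ as in Lemma 2.3, with a common constant $m_0$. The notation $\mathcal E(s_j^m)$ refers to the $j$-th chart.

### 5.1. Solvability

Apply Lemma 4.3(1) with $J=0$, together with Proposition 3.1. For each $j$, some term $N_j$ of the derived series of some $\Gamma(s_j^{m'})$ lies in $L$. The product $N_*=N_1\cdots N_\nu\le L$ is normal in $\Gamma$. By (7) and (8), it contains every $\mathcal E_R(s_j^m)$ for large $m$.

Starting from $J_0=0$, use Lemma 4.3(1) to choose successive ideals $J_j=J_{j-1}+s_j^{k_j}R$ such that a term of the derived series of $\Gamma(J_j)$ lies in $N_*\Gamma(J_{j-1})$. By induction, $\Gamma(J_\nu)$ has solvable image in $\Gamma/N_*$.

The ideal $J_\nu$ contains some $I^k$, and $\Gamma/\Gamma(I^k)$ is nilpotent. Hence $\Gamma/N_*$ is solvable, which proves (1). Fix $\ell$ such that the $\ell$-th derived subgroup
$$D=\Gamma^{(\ell)}$$
lies in $L$.

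### 5.2. The closure

**Lemma 5.1.** *For each $m\ge m_0$ there is $N$ with the following property. Every $A\in\Gamma(I^N)$ is a product of elements of the groups $\mathcal E_{R_t}(s_j^m)$, for some symmetric $t\in1+I$ depending on $A$.*

*Proof.* Repeat the preceding induction over $R_{\rm loc}$, using Lemma 4.3(2). Take $N\ge2$ with $I^N\subset J_\nu$. Both $A$ and the elementary factors have determinant $1$, so the induction factors $A$ completely. The finitely many parameters have a common symmetric denominator $t\in 1+I$. ∎

Take $m$ large enough for Proposition 3.1. In the factorization of $A$, replace $1/t$ by an element of $R$ congruent to it modulo $I^k$. The result is an element of $L$ congruent to $A$ modulo $I^k$. Thus $\Gamma(I^N)\le\Gamma_0$. The group $r(\mathcal I)\Gamma(I^N)$ is open, hence closed, and (2) follows.

### 5.3. Normality

We split a separating twist into a factor in $D$ and a factor that commutes, modulo $D$, with a given element of $\Gamma(I^N)$.

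**Lemma 5.2.** *Let $v$ be a lift of a separating curve, and let $t\in1+I$ be symmetric. Then $T(v,1)\in D\,\Gamma(t^k)$ for every $k$.*

*Proof.* Consider the ideal $\mathfrak j=\{p\in R^+:T(v,pR^+)\subset D\}$ of $R^+$. We claim that it lies in no maximal ideal $\mathfrak m\not\supset I$ of $R$.

Choose $g$ disjoint handles, and lifts of their boundaries, such that $c=\sum c_i$ and $v$ is a subsum up to a unit. The character of $\mathfrak m$ is nontrivial on some handle $S_l$. Up to a unit, $v$ is then an integer combination of $c$ and the $c_i$ with $i\ne l$.

Let $u,w$ be two of these vectors, possibly equal. Their curves miss a subsurface of genus $g-2$ with one boundary component containing $S_l$. Apply Lemmas 2.2 and 2.3 in that subsurface. We obtain $s\notin\mathfrak m$ and $g-3\ge3$ hyperbolic pairs in $Z_s$ orthogonal to $u$ and $w$.

Form elementary groups from these pairs and $u,w$, as in Section 3. At deep levels they lie in $\Gamma$, and by (4) they satisfy (8). Hence $E(u,qw)\in D$ whenever a large power of $s$ divides $q$. By biadditivity, there is a symmetric $f\notin\mathfrak m$ with $E(v,qv)\in D$ for all $q\in fR$. By (5), $sf\in\mathfrak j$. This proves the claim.

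Since $R$ is integral over $R^+$, the claim gives $\mathfrak j+t^kR^+=R^+$. Write $1=p+t^kp'$ accordingly. Then $T(v,1)=T(v,p)T(v,t^kp')$. ∎

**Lemma 5.3.** *There is $N$ such that for each $A\in\Gamma(I^N)$ there is a symmetric $t\in1+I$ with $[A,\Gamma(t^k)]\subset D$ for all large $k$.*

*Proof.* Put $m_1=(5\cdot2^\ell+1)m_0$ and $m=2(m_1+m_0)$. Choose $N$, and then $t$, by Lemma 5.1.

Let $\mathcal Y$ be the group of sequences $(y_i)$ with $y_i\in\Gamma(t^{k_i})$ for some $k_i\to\infty$. We identify sequences that eventually agree. Let $\mathcal N$ be the normal subgroup defined in the same way by $y_i\in\Gamma(t^{k_i})^{(\ell)}$. Conjugation by a fixed element of $\Gamma(R_t)$ loses only a bounded power of $t$. So $\Gamma(R_t)$ acts on $\mathcal Y/\mathcal N$.

It suffices to show that $A$ acts trivially. By Lemma 5.1, we need only show this for $\mathcal E_{R_t}(s^m)$ in each chart.

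Let $\mathcal Y'\trianglelefteq\mathcal Y$ be defined by $y_i\in\Gamma(s^{m_1}t^{k_i})$, and let $x=E(u,qw)$ be a generator of $\mathcal E_{R_t}(s^{m_1+m_0})$. Since $x\equiv1$ modulo $s^{m_1}R_t$, we have $[x,\mathcal Y]\subset\mathcal Y'$. We claim that also
$$[x,\mathcal Y']\subset\mathcal N.$$

If $u=w=c$, then $x$ is central. Otherwise we may assume $u=e_j$. Let $\delta$ multiply $e_{\pm j}$ by $t^{\pm b}$ and fix the other basis vectors. Choose $b$ so large that $\delta x\delta^{-1}\in\mathcal E_R(1)$. Conjugation by $\delta^{\pm1}$ carries $G_R(t^{2b}f)$ into $G_R(f)$, and $\mathcal E_R(t^{2b}f)$ into $\mathcal E_R(f)$.

Let $y\in\Gamma(s^{m_1}t^k)$. By (7), the element $\delta[x,y]\delta^{-1}$ lies in $G_R(s^{m_1-m_0}t^{k-2b})$. By (K1), its Levi part lies in $EU$ of the same level. Lemma 4.2, followed by (8) and (7), gives
$$[x,y]\in\mathcal E_R\big((s^{m_0}t^{k'})^{2^\ell}\big)\le\Gamma(t^{k'})^{(\ell)},$$
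where $k'\to\infty$ with $k$. This proves the claim.

Automorphisms of a group that are trivial on a given normal subgroup and on its quotient commute with each other. So the commutator subgroup of $\mathcal E_{R_t}(s^{m_1+m_0})$ acts trivially on $\mathcal Y/\mathcal N$. By (8), that subgroup contains $\mathcal E_{R_t}(s^m)$. ∎

By Lemmas 5.2 and 5.3, for large $N$ the group $\Gamma(I^N)$ commutes modulo $D$ with every separating twist. Since $D\le L$, it normalizes $L$. Part (2) remains true when $N$ is increased, so (3) follows.

### 5.4. Finite index

We compare leading terms, as Salter does for the Burau representation [Sal21a]. The top constituents below were found in the Johnson image by Asada–Nakamura [AN95].

Let $V=H\otimes\mathbb Q$, with symplectic form $\omega$. Identify $u\otimes w$ with the endomorphism $x\mapsto\omega(x,w)u$. The leading term of $A\in\Gamma(I^k)$ is a tensor
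$$Y\in V\otimes V\otimes\operatorname{Sym}^kV.$$
Unitarity says that exchanging the first two factors multiplies $Y$ by $(-1)^k$. The equation $\partial A=\partial$ says that multiplying the first factor into the third kills $Y$. By Pieri's rule, $Y$ lies in the Schur module $\mathbb S_{(k,2)}V$ for even $k$, and in $\mathbb S_{(k,1,1)}V$ for odd $k$.

For $k=1$ this module is $\Lambda^3V$, and by (2) it is spanned by leading terms from $r(\mathcal I)$. For $k\ge2$, Littlewood's branching rule [FH91, §25.3] gives the decompositions into irreducible $\operatorname{Sp}(V)$-modules
$$\mathbb S_{(k,2)}V=[k,2]+[k-1,1]+[k-2],\qquad \mathbb S_{(k,1,1)}V=[k,1,1]+[k-1,1]+[k].$$
Here $\det A=1$, so $Y$ has trace zero. The trace is nonzero on $\mathbb S_{(k,1,1)}V$, as one sees on polynomial multiples of $\Lambda^3V$. Thus the leading terms from $\Gamma(I^k)$ span a module of length at most $3$ for even $k$, and at most $2$ for odd $k$.

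Take five disjoint handles with symplectic bases $a_i,b_i$, and set $h=a_5$. For distinct $i,j\le4$, push $S_i$ along a simple loop representing $h$ and missing $S_j$. Lemma 2.1 then gives $E(c_i,qc_j)\in L$ for all $q\in\mathbb Z[h^{\pm1}]$, with suitable lifts. Up to sign, $c_i$ has leading term
$$\kappa_i=a_i\otimes b_i-b_i\otimes a_i\in V\otimes\operatorname{Sym}^1V.$$
Taking $q=(h-1)^{k-2}$ therefore produces, up to sign, the leading term
$$Y_{ij}=h^{k-2}\big(\kappa_i\kappa_j+(-1)^k\kappa_j\kappa_i\big).$$

Let $\operatorname{div}$ contract the first factor $u$ into the polynomial factor, using the derivation $x\mapsto\omega(u,x)$. This operation is $\operatorname{Sp}(V)$-equivariant, and
$$\operatorname{div}Y_{ij}=2h^{k-2}\big(\kappa_j+(-1)^k\kappa_i\big),\qquad \operatorname{div}^2Y_{ij}=4h^{k-2}\big(1+(-1)^k\big).$$
It follows that:

* $Y_{13}-Y_{14}-Y_{23}+Y_{24}$ is nonzero and is killed by $\operatorname{div}$;
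* $Y_{13}-Y_{14}$ is killed by $\operatorname{div}^2$ but not by $\operatorname{div}$;
* for even $k$, $Y_{13}$ is not killed by $\operatorname{div}^2$.

The span of the leading terms from $L$ is invariant under $\operatorname{Sp}_{2g}(\mathbb Z)$, hence under $\operatorname{Sp}(V)$. The list shows that its length attains the upper bound. So $r(\mathcal I)\cap\Gamma(I^k)$ has finite-index image in the finitely generated abelian group $\Gamma(I^k)/\Gamma(I^{k+1})$. Applying this for each $k<N$ proves (4), and completes the proof of Theorem B. ∎

## 6. Higher signatures

This section defines the obstruction, checks that it vanishes on mapping classes, and realizes it on hyperbolic modules of large rank.

Let $\mathcal V$ be a complex vector bundle over a torus $X$, with a nondegenerate skew-Hermitian form. Multiply the form by $\sqrt{-1}$, and split $\mathcal V$ orthogonally into positive and negative subbundles. Put
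$$\operatorname{sig}\mathcal V=\operatorname{ch}\mathcal V^+-\operatorname{ch}\mathcal V^-.$$

**Definition 6.1.** An isometry $A$ of $\mathcal V$ has a mapping torus $\mathcal V_A$ over $X\times S^1$. Its *signature* $\sigma(A)\in H^{\rm odd}(X;\mathbb Q)$ is the integral of $\operatorname{sig}\mathcal V_A$ along $S^1$.

The signature is natural, homotopy invariant, and additive under orthogonal sums. It is a homomorphism, because a rotation deforms $A\oplus A'$ to $AA'\oplus1$. Its values are integral, as the Chern character on a torus is integral.

It vanishes on Eichler transformations, by the path $E(u,\lambda v,\lambda^2p)$ for $0\le\lambda\le1$. On a trivial hyperbolic bundle it also vanishes on $\operatorname{diag}(\alpha,\alpha^{*-1})$. Indeed, $\alpha$ deforms to a unitary matrix, which then acts identically on the positive and negative parts.

Now take $X=\operatorname{Hom}(H,S^1)$, so that $H^d(X;\mathbb Q)=\Lambda^dV$. Specializing $M$ at characters gives a bundle $\mathcal V_g$ with the $\Gamma$-invariant skew-Hermitian form
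$$\langle x,y\rangle-\tfrac12\partial x\,\overline{\partial y}.$$
This form is nondegenerate. A vector in its radical has $\partial x=0$, by pairing with $c$, and so lies in the radical of $\langle\ ,\ \rangle$.

For $d\le g$, let $\Lambda^d_0V\subset\Lambda^dV$ be the irreducible summand spanned by wedges of pairwise orthogonal vectors. Its dimension is $\binom{2g}{d}-\binom{2g}{d-2}$. Let
$$\sigma_d:\Gamma\to\Lambda^d_0V$$
be the corresponding component of $\sigma$.

**Lemma 6.2.** *For $3<d\le g$, the homomorphism $\sigma_d$ kills $r(\mathcal I)$.*

*Proof.* It kills $L$, which is generated by transvections. By (2) and naturality, it induces an $\operatorname{Sp}_{2g}(\mathbb Z)$-equivariant map $\Lambda^3V\to\Lambda^d_0V$. This map is zero by Schur's lemma. ∎

Write $R_d=\mathbb Z[a_1^{\pm1},\dots,a_d^{\pm1}]$.

**Lemma 6.3.** *Let $d\equiv3\pmod4$. For some $n$ there is $A\in U_{2n}(R_d)$ whose signature is nonzero in degree $d$.*

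*Proof.* Start in genus one. The section $c=\pm((1-b)\tilde\alpha-(1-a)\tilde\beta)$ of $\mathcal V_1$ is isotropic and vanishes only at the trivial character. Its projections to the line bundles $\mathcal V_1^\pm$ therefore vanish only there. In coordinates $a=e^{i\theta}$ and $b=e^{i\phi}$, their linear terms are nonzero multiples of $\phi+i\theta$ and $\phi-i\theta$. These zeros have opposite indices. So $\operatorname{sig}\mathcal V_1$ is twice a generator of $H^2$.

To remove the denominator $2$ from the form, write the Gram matrix of the even unimodular lattice $E_8$ as $C+C^{\mathsf T}$, with $C$ integral. For the genus one module $M$, define a form on $M\otimes\mathbb Z^8$ by
$$(x\otimes\epsilon_i,\ y\otimes\epsilon_j)\longmapsto\langle x,y\rangle(C_{ij}+C_{ji})-\partial x\,\overline{\partial y}\,C_{ij}.$$
It is skew-Hermitian by (1). We have $-\partial x\,\overline{\partial y}=\langle(\partial x)c,y\rangle$, and the map $x\mapsto(\partial x)c$ has square zero. So this form differs from the tensor product form by a unipotent operator, and it is unimodular.

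For the same reason it stays nondegenerate as $C$ is deformed linearly to $(C+C^{\mathsf T})/2$. Its signature class is therefore $8\operatorname{sig}\mathcal V_1$.

Let $Q$ be the tensor product of $(d-1)/2$ copies of this form, in the variables $a_1,\dots,a_{d-1}$. The number of factors is odd, so $Q$ is skew-Hermitian. By multiplicativity, $\operatorname{sig}Q$ is a nonzero multiple of $a_1\wedge\dots\wedge a_{d-1}$.

The form $Q\oplus(-Q)$ is hyperbolic over $R_d$. Indeed, the diagonal is a Lagrangian summand, and every skew-Hermitian matrix over $R_d$ is of the form $\Theta-\Theta^*$. Let $A$ act by $a_d$ on $Q$ and by $1$ on $-Q$. Then $\sigma(A)=\pm\operatorname{sig}Q\wedge a_d\neq0$. ∎

## 7. The destabilization process

The goal of this section is to lower the rank in Lemma 6.3 to $n=d-1$.

**Proposition 7.1.** *Let $n\ge d\ge10$. For every $A\in U_{2n}(R_d)$ there is $A'\in U_{2n-2}(R_d)$ with $\sigma(A')=\sigma(A)$.*

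We will arrange that some coordinates of $Ae_1$ generate an ideal comaximal with its conjugate. Modulo that ideal the unitary group acts like a general linear group, which has a better stable range.

### 7.1. General position over the integers

Let $R_d^+$ be the symmetric subring. It is a finitely generated ring, and $R_d$ is a finite module over it. For a closed set $X\subset\operatorname{Spec}R_d[T_1,\dots,T_m]$ and $\tau\in(R_d^+)^m$, let $X(\tau)\subset\operatorname{Spec}R_d$ be obtained by substituting $T=\tau$.

Given $\delta\ge1$, call a maximal ideal of $R_d^+$ *small* if its residue field has at most $2\delta$ elements. There are finitely many small ideals.

**Lemma 7.2.** *Let $X,X'$ be such closed sets. Suppose that $X$ is defined by polynomials of degree at most $\delta$ in $T$, that $\dim X<m$, and that $X(0)$ has no point above a small ideal. Then there is $\tau$ with*
$$X(\tau)=\varnothing,\qquad\dim X'(\tau)\le\max(0,\dim X'-m).$$

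*Proof.* We choose $\tau_m,\dots,\tau_1$ successively, each in the intersection of the small ideals. Then $X(\tau)$ will have no point above a small ideal, so components lying above those ideals may be ignored at every stage.

We require that $T_m-\tau_m$ not vanish identically on any irreducible component of the following two types:

1. a component of $X$ or $X'$ that does not lie over a single closed point;
2. a component of $X$ of dimension $m-1$ lying over a maximal ideal that is not small.

Since $\dim X<m$, each closed fiber of $X$ lies in a hypersurface of degree at most $\delta$. It therefore contains at most $\delta$ hyperplanes of the form $T_m=\text{constant}$. At most two maximal ideals of $R_d$ lie above each maximal ideal of $R_d^+$. So components of type (2) exclude at most $2\delta$ residues at each of finitely many ideals that are not small.

By the Chinese remainder theorem, a coset of a finite-index ideal remains available. Each component of type (1) excludes at most one coset of a nonmaximal prime, which has infinite index. By B. H. Neumann's lemma, finitely many such cosets cannot cover a coset of finite index. Hence $\tau_m$ exists.

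After substitution, the part of $X$ under consideration has dimension less than $m-1$, and the degree bound persists. Away from finitely many closed fibers, the dimension of $X'$ has dropped. Repeat $m$ times. ∎

### 7.2. Proof of Proposition 7.1

Write $\xi=Ae_1=\sum(x_ie_i+y_ie_{-i})$. We may change $\xi$ by Eichler transformations and by matrices $\operatorname{diag}(\alpha,\alpha^{*-1})$, since these have zero signature. Put $k=n-4$.

*Step 1: a family of transformations.* Let $\epsilon_1,\dots,\epsilon_{2n+2}$ alternate between $e_n$ and $e_{-n}$. Apply successively the transformations $E(\epsilon_j,v_j,p_j)$, where $v_j$ lies in the first $n-1$ hyperbolic planes and
$$p_j=\sum_i x_i(v_j)\overline{y_i(v_j)}.$$
Write each coordinate of each $v_j$ as a combination of fixed generators of $R_d$ over $R_d^+$. Use independent symmetric indeterminates $T_1,\dots,T_m$ as the coefficients.

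The coordinates of the resulting vector define three closed sets:

* $X'$, where $x_1,\dots,x_k$ vanish;
* $X_1$, where $x_1,\dots,x_k$ and their conjugates vanish;
* $X_2$, where $x_1,\dots,x_k$ and the six coordinates $x_i,y_i$ with $k<i<n$ vanish.

The set $X=X_1\cup X_2$ is defined in degree at most some $\delta$ that does not depend on $\xi$.

*Step 2: dimensions.* Let $\chi$ be a homomorphism from $R_d$ to the algebraic closure of a finite field, and let $\bar\chi$ be its composite with the involution. On the fiber over $\chi$, the coordinates of the $\chi(v_j)$ are independent linear forms in $T$. If $\chi\ne\bar\chi$, the coordinates of all the $\chi(v_j)$ and $\bar\chi(v_j)$ are jointly independent, by linear independence of characters.

Let $b$ denote the component of the current vector $\xi$ in the first $n-1$ planes, and let $\lambda_j=\langle\xi,\epsilon_j\rangle$ just before step $j$. That step replaces $b$ by $b+\lambda_jv_j$. It also adds $\langle b,v_j\rangle+p_j\lambda_j$ to the coefficient of $\epsilon_j$. The new value of this coefficient is $\pm\lambda_{j+1}$.

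Suppose that $\chi(\lambda_j)=0$ for every $j$. Then $\chi(b)$ never changes, and it is nonzero because $\xi$ is unimodular. For $2\le j\le2n+1$ we obtain a nontrivial linear condition $\chi\langle b,v_j\rangle=0$. This locus therefore has codimension at least $2n$. The same holds for $\bar\chi$.

Stratify the rest of the fiber by the last index $j$ with $\chi(\lambda_j)\ne0$ and the last index $j'$ with $\bar\chi(\lambda_{j'})\ne0$. The vanishing of a coordinate of the final $\chi(b)$ determines the corresponding coordinate of $\chi(v_j)$ in terms of the parameters of earlier steps. The same is true for $\bar\chi(b)$ and $\bar\chi(v_{j'})$.

So the fibers of $X'$ and $X_2$ have codimension at least $k$ and $k+6$, respectively. The fiber of $X_1$ has codimension at least $2k$ when $\chi\ne\bar\chi$, and at least $k$ otherwise.

The base has dimension $d+1$. The locus $\chi=\bar\chi$ is defined by $a_i^2=1$ for all $i$, and has dimension $1$. Our hypotheses give
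$$2k>d+1,\qquad k+6>d+1,\qquad k>1.$$
Hence $\dim X<m$ and $\dim X'\le m+5$.

*Step 3: the small ideals.* Reduce modulo the intersection of the maximal ideals above small ideals. The unitary group becomes a product of symplectic, unitary and general linear groups over finite fields. In each of them, $A$ is a product of elementary matrices times a diagonal matrix.

These elementary matrices lift to $R_d$, because symmetric parameters lift. Indeed, in a factor with nontrivial involution they are traces, and a factor with trivial involution is a prime field. The factors can be treated simultaneously by the Chinese remainder theorem in $R_d^+$.

We may therefore assume from the outset that $x_1$ is a unit above every small ideal. This does not change $\delta$, and it makes $X(0)$ empty above those ideals.

*Step 4: splitting off a plane.* By Lemma 7.2, we can arrange that $\mathfrak a=(x_1,\dots,x_k)$ satisfies
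$$\mathfrak a+\bar{\mathfrak a}=R_d,\qquad \dim R_d/\mathfrak a\le5,$$
and that the eight coordinates in the last four planes are unimodular modulo $\mathfrak a$.

Every residue class modulo $\mathfrak a$ has a representative $q$ with $\bar q\in\mathfrak a$. Let $u,w$ be orthogonal basis vectors in the last four planes, possibly equal. Then $E(u,qw)$ fixes $x_1,\dots,x_k$, and modulo $\mathfrak a$ it acts by
$$\xi\mapsto\xi+q\langle\xi,u\rangle w.$$
These maps give all elementary operations on the eight coordinates over $R_d/\mathfrak a$.

By Bass's stable range theorem [Bas68], elementary operations are transitive on unimodular vectors whose length is at least the dimension of the Noetherian ring plus two. We can thus make $x_n\equiv1\pmod{\mathfrak a}$. Now $(x_1,\dots,x_n)$ is unimodular.

Finitely generated projective $R_d$-modules are free [Swa78]. So some $\operatorname{diag}(\alpha,\alpha^{*-1})$ makes $(x_1,\dots,x_n)=(1,0,\dots,0)$. Since $\xi$ is isotropic, a transformation $E(e_{-1},\cdot,\cdot)$ carries it to $e_1$. A transformation $E(e_1,\cdot,\cdot)$ then returns the image of $e_{-1}$ to $e_{-1}$. The resulting matrix lies in $U_{2n-2}(R_d)$. ∎

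## 8. Proof of Theorem A

Fix $d\equiv3\pmod4$ with $11\le d\le g$. Put $z=\prod_{i\le d}(1-a_i)$ and $s=z\bar z$.

### 8.1. A preparatory lemma

**Lemma 8.1.** *For every $m\ge1$ there is $A\in U_{2d-2}(R_d)$ such that $A\equiv1\pmod{s^m}$ and $\sigma(A)$ is a nonzero multiple of $a_1\wedge\dots\wedge a_d$.*

*Proof.* Lemma 6.3 and Proposition 7.1 give $A\in U_{2d-2}(R_d)$ with nonzero signature in degree $d$. For $i=1,\dots,d$ in turn, replace $A$ by $A\,(A|_{a_i=1})^{-1}$. The signature of each correction is pulled back from a torus of dimension $d-1$, so the top component is unchanged.

The resulting matrix is the identity whenever some $a_i=1$. Hence $A\equiv1\pmod z$ and $\det A=1$. Moreover $\sigma(A)$ restricts to zero on each subtorus $a_i=1$, so it has only a top component.

The ideal $(z)$ is nilpotent modulo $s^m$. By Lemma 4.1, $A$ is a product of elementary matrices modulo $s^m$. These lift to $R_d$. Indeed, if $p-\bar p=s^mp'$, then $p'$ is skew, so $p'=q-\bar q$ for some $q$, and $p-s^mq$ is symmetric. Dividing $A$ by the lifted product leaves $\sigma(A)$ unchanged and gives the congruence. ∎

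### 8.2. Conclusion of the proof

Choose $d$ disjoint handles with classes $a_1,\dots,a_d$ as in Section 2.3, and regard $R_d$ as a subring of $R$. By Lemma 2.2,
$$M_s=P\oplus P^\perp,$$
where $P\subset Z_s$ is hyperbolic of rank $2d-2$. Let $\widehat A$ act on $P$ by the matrix $A$ of Lemma 8.1, and trivially on $P^\perp$. The denominators in this splitting are fixed powers of $s$, and $s\in I$. So for any given $k$, taking $m$ large ensures that $\widehat A\in\Gamma(I^k)$.

We claim that $\sigma(\widehat A)$ is the pullback of $\sigma(A)$. Near the locus $s=0$ in the character torus, write $A=\exp Y$ with $Y=O(s^m)$. Scaling $Y$ by a cutoff function deforms $A$ to an isometry that is the identity near this locus. The bound $O(s^m)$ persists during the deformation, so for large $m$ it also deforms $\widehat A$ continuously on the whole torus.

Both signatures now come from compactly supported classes on the open set $s\ne0$. There $\mathcal V_g$ is the orthogonal sum of the trivial hyperbolic bundle $P$ and a bundle on which $\widehat A$ is the identity. The two compactly supported classes agree, which proves the claim.

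Thus $\sigma(\Gamma(I^k))$ contains a nonzero multiple of $a_1\wedge\dots\wedge a_d$. As the handles vary, these wedges span $\Lambda_0^dV$. Consider the homomorphism
$$(\sigma_d)_d:\ \Gamma\longrightarrow\bigoplus_{\substack{11\le d\le g\\ d\equiv3\ (4)}}\Lambda_0^dV.$$
Its image lies in a lattice, since $\sigma$ is integral. The image of every $\Gamma(I^k)$ has full rank $\rho$. By Lemma 6.2, it kills $r(\mathcal I)$. ∎
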